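\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A Sturm bound for the congruence property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a component of a vector-valued modular function on $\SL_2(\ZZ)$ with poles of order at most $\nu$ at the cusp. We show that if the first $C(1+\nu+\log H)$ Fourier coefficients of $f$ are algebraic integers whose conjugates are bounded by $H$, then $f$ is a sum of quasimodular forms on a congruence subgroup. The constant $C$ is polynomial in the dimension and in the logarithm of the denominator of the leading exponent. Nothing is assumed about the representation, and the dependence on $\nu$ and $H$ is best possible. As an application, a genus zero subgroup of index $n$ is a congruence subgroup once the first $O(n^{27})$ coefficients of its Hauptmodul are algebraic integers.
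\end{abstract}
\maketitle

\section{Introduction}\label{S1}

Write $\Gamma=\SL_2(\ZZ)$, with its standard generators $S$ and $T$, and let $q=e^{2\pi i\tau}$ for $\tau$ in the upper half-plane $\HH$. A \emph{vector-valued modular function} of dimension $n$ and pole order at most $\nu\geq 0$ is a holomorphic map $F:\HH\to\CC^n$ such that
\[
F(\gamma\tau)=\rho(\gamma)F(\tau)\qquad(\gamma\in\Gamma)
\]
for some representation $\rho$, and $F=O(|q|^{-\nu})$ as $\im\tau\to\infty$ in vertical strips. We allow $\rho$ to have infinite image, and we allow the logarithmic case \cite{KM}, in which $\rho(T)$ is not diagonalizable. Throughout, $f$ is a component of $F$ with an expansion
\begin{equation}\label{fdef}
f=q^h\sum_{m\geq0}a_mq^m,\qquad a_0\neq0,\quad h\in\tfrac1N\ZZ.
\end{equation}
We say that $f$ has \emph{congruence type} if it is a polynomial in the Eisenstein series $E_2$ and in weakly holomorphic modular forms of integral weight on a congruence subgroup.

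\medskip
Atkin and Swinnerton-Dyer \cite{ASD} observed that noncongruence forms give themselves away through their denominators. Calegari, Dimitrov and Tang \cite{CDT} proved that this always happens, and settled Mason's vector-valued form of the conjecture: if $\rho(T)$ is diagonalizable and \emph{all} the $a_m$ are integers, then $f$ is modular on a congruence subgroup. In practice only finitely many $a_m$ are available. In the classification of characters of rational conformal field theories begun in \cite{MMS}, one solves a modular differential equation and accepts the solution if its coefficients are integers up to some chosen order. For example, the order in \cite{GS} is usually $80$. This raises the following problem.
\begin{quote}
How many coefficients of $f$ must be integers before we may conclude that $f$ has congruence type?
\end{quote}
The purpose of this paper is to answer it, up to a factor depending only on $n$ and $N$.

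\medskip
Sturm's bound \cite{St} does not apply, because it assumes that the form is already known to be modular on a congruence subgroup. The quantitative results on denominators that we know of are asymptotic. Guo \cite{Gu} treats noncongruence forms of Wohlfahrt level $N$ with rational coefficients. If $d_X$ is the common denominator of the coefficients with exponent at most $X$, he proves $\limsup X^{-1}\log d_X\gg_\epsilon N^{-2-\epsilon}$. Wang, Yi and Zhang \cite{WYZ} prove exponential growth of denominators for the antiderivative of the discriminant $\Delta$. Neither statement says by which term the growth must have begun. We need an inequality that holds at every $X$ beyond a known point, uniformly in $\rho$ and $F$.

\medskip
We obtain one from the translates $f(\tau+b/\ell)$, for a single auxiliary prime $\ell$. If $f$ does not have congruence type, many of them are independent. On the other hand $e^{2\pi i/\ell}$ is $\ell$-adically close to $1$, so Taylor's formula in the variable $j$ approximates all of them by derivatives of $f$. This produces a nonzero determinant of Fourier coefficients that is divisible by a large power of $\ell$.

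\medskip
The closest precedent for this argument is \cite{WYZ}, which compares the $2$-adic and complex sizes of such a determinant, built from twists of the antiderivative of $\Delta$. Overconvergence was put to Diophantine use by Calegari \cite{Ca}, and the action of $q\mapsto\zeta q$ on $p$-adic modular forms is studied in \cite{Ho}. The use of an amalgam and of the congruence subgroup property follows \cite[\S4]{CDT}, which builds on ideas of Serre and Berger. Our zero estimate is Mason's modular Wronskian \cite{Ma}. We do not use the main theorem of \cite{CDT}.

\medskip
All constants $C,C_0,C_1$, and all implied constants, are absolute and effective, except those in growth conditions at the cusp. Call a prime $\ell$ \emph{admissible} if
\[
\ell\nmid N\quad\text{and}\quad \ell\geq C_0n^2+\log N,
\]
where $C_0$ is fixed in Section \ref{S3}. By Chebyshev's estimates there is an admissible prime $\ell=O(n^2+\log N)$.

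\begin{thm}\label{thm1}
Let $f$ be as in \eqref{fdef} and let $\ell$ be admissible. Suppose that one of the following holds for some integer $X$.
\begin{enumerate}
\item[(a)] $a_0,\dots,a_X$ are algebraic integers, all their conjugates have absolute value at most $H$, and
\[
X\geq\ell^{13}+\ell^7\nu+\ell^4\log H.
\]
\item[(b)] $a_0,\dots,a_X$ are rational integers, and
\[
X\geq C\big(\ell^{13}+\ell^8(\nu+\log B)\big),
\]
where $B\geq2$ bounds the operator norms of $\rho(S)$ and $\rho(T)^{\pm1}$, and bounds $|q|^\nu\|F\|$ on the standard fundamental domain.
\end{enumerate}
Then $f$ has congruence type. If $\rho(T)$ is diagonalizable, $f$ is a modular function on a congruence subgroup.
\end{thm}

\begin{thm}\label{thm2}
Let $G\subseteq\PSL_2(\ZZ)$ have genus zero and index $n$. Let $w$ be the width of its cusp $\infty$, and let $t=q^{-1/w}+\sum_{m\geq1}b_mq^{m/w}$ be its normalized Hauptmodul. If $b_m$ is an algebraic integer for all $m\leq Cn^{27}$, then $G$ is a congruence subgroup.
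\end{thm}

\begin{rmk}
A form of integral weight $k$ is brought to weight zero on dividing by $\eta^{2k}$. This preserves the integrality of $a_0,\dots,a_X$, and adds $O(\sqrt{|k|X})$ to $\log H$.
\end{rmk}

Both theorems come from a more precise statement about heights. Let $\hgt$ denote the absolute logarithmic Weil height on projective space.

\begin{thm}\label{thm3}
Let $f$ be as in \eqref{fdef}, let $\ell$ be admissible, and let $X\geq\ell^{13}+\ell^7\nu$. If $a_0,\dots,a_X$ are algebraic, then either the conclusions of Theorem \ref{thm1} hold, or
\[
\hgt(a_0:\dots:a_X)>X/\ell^4 .
\]
\end{thm}

\section{An $\ell$-adic change of variable}\label{S2}

In this section $\ell$ is any prime with $\ell\nmid N$, $\ell\geq300n$ and $\ell\geq\log N$. Let $V$ be the span of the functions $f\circ\gamma$, $\gamma\in\Gamma$, so that $\dim V\leq n$. We use the derivations
\[
\theta=q\frac{d}{dq},\qquad \partial=\frac{d}{dj},\qquad
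\nabla=j(j-1728)\partial=-\frac{E_4E_6}{\Delta}\theta ,
\]
the last of which is, up to a scalar, the operator of Bantay and Gannon \cite{BG}.

Say that $\Phi$ has \emph{growth} $\mu\geq0$ if it is holomorphic on $\HH$ and $\Phi\circ\gamma=O(|q|^{-\mu})$ in vertical strips, for each $\gamma\in\Gamma$. Then $j\Phi$ and, by Cauchy's estimate, $\nabla\Phi$ have growth $\mu+1$. Hence
\begin{equation}\label{higher}
\big(j(j-1728)\big)^t\partial^t\Phi\quad\text{has growth }\mu+t,
\end{equation}
because one passes from $t$ to $t+1$ by applying $\nabla-t(2j-1728)$.

\begin{lem}\label{zero}
Let $\Phi=q^\alpha(c+O(q))$, with $c\neq0$ and $\alpha\in\QQ$, have growth $\mu$. Suppose that $\Phi$ lies in a $\partial$-stable $\CC(j)$-space of meromorphic functions of dimension at most $r$. Then $-\mu\leq\alpha\leq(r-1)\mu+r^2$.
\end{lem}

\begin{proof}
The lower bound is clear. The function $\Phi$ satisfies a linear differential equation of order at most $r$ over $\CC(j)$, and each $\Phi\circ\gamma$ satisfies the same equation. Let $\Phi_1=\Phi,\dots,\Phi_m$ be a basis of their span, so $m\leq r$. The Wronskian $\det(\theta^{i-1}\Phi_k)$ is nonzero and holomorphic on $\HH$. It has weight $m(m-1)$ and a character of order dividing $12$, and it is $O(|q|^{\alpha-(m-1)\mu})$. The valence formula gives $\alpha-(m-1)\mu\leq m(m-1)/12$.
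\end{proof}

Let $\cM$ be the $\CC(j)$-span of the $\nabla^if$, $0\leq i<n$, and let $\cM(\mu)$ consist of its elements of growth $\mu$.

\begin{lem}\label{dim}
The space $\cM$ is $\partial$-stable, $\dim_\CC\cM(\mu)\leq n\mu+n^2+1$, and $-\nu\leq h\leq n\nu+n^2$.
\end{lem}

\begin{proof}
Let $f_1,\dots,f_m$ be a basis of $V$. The vectors $(\nabla^if_1,\dots,\nabla^if_m)$, $0\leq i\leq m$, satisfy a linear relation whose coefficients are their maximal minors, and the coefficient of the last vector is nonzero. These minors transform by one and the same character of $\Gamma$ and grow at most exponentially, so their ratios lie in $\CC(j)$. This proves the first assertion. The others follow from Lemma \ref{zero}, since $\cM\subseteq q^h\CC((q))$.
\end{proof}

Put $\zeta=e^{2\pi i/\ell}$. For $\alpha\in\ZZ_{(\ell)}$ we define $\zeta^\alpha$ by reducing $\alpha$ modulo $\ell$. For $b\in\ZZ/\ell$, let $g\mapsto g_b$ be the operation $q^\alpha\mapsto\zeta^{b\alpha}q^\alpha$ on $q$-expansions. Then $j_b=j(\tau+b/\ell)$, and for $g\in\cM$ the function $g_b$ is a root of unity times $g(\tau+b/\ell)$. An integer matrix of determinant $\ell^2$ is an element of $\Gamma$ times an upper triangular integer matrix. Therefore
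\begin{equation}\label{growth}
\text{if $g$ has growth $\mu$, then $g_b$ has growth $\ell^2\mu$.}
\end{equation}

Let $L=\CC(j_0,\dots,j_{\ell-1})$. An element of $\Gamma$ fixes $j_b$ exactly when its conjugate by $\left(\begin{smallmatrix}1&b/\ell\\0&1\end{smallmatrix}\right)$ is integral. Multiplying out, we find that $L$ is the field of modular functions for
\[
\Gamma'=\{\gamma\in\Gamma_0(\ell^2):\gamma_{22}\equiv\pm1\bmod\ell\},
\]
and that
\begin{equation}\label{diamond}
j_b\circ\gamma=j_{cb},\quad c=\gamma_{22}^2,\qquad\text{for }\gamma\in\Gamma_0(\ell^2).
\end{equation}
The degree $\Lambda=[L:\CC(j)]=\ell(\ell^2-1)/2$ lies between $\ell^3/3$ and $\ell^3/2$. Define
\[
W=\sum_{b\in\ZZ/\ell}\ \sum_{i<n}L\cdot(\nabla^if)_b,\qquad R=\dim_LW\leq n\ell .
\]
Translation by $b/\ell$ preserves $L$ and carries $\partial$ to an $L^\times$-multiple of $\partial$. So $W$ is $\partial$-stable.

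\medskip
The next lemma says that $L$, although its degree is about $\ell^3/2$, looks $\ell$-adically like an extension of degree $\ell'=(\ell-1)/2$. Identify $\CC$ with $\CC_\ell$ by any field isomorphism. Let $\cO$ be the valuation ring and put $\varpi=\zeta-1$.

\begin{lem}\label{over}
There are a nonzero $\sigma\in\CC[j]$ and a nonzero $Q\in\CC((q))$ with the following property. Let $k\geq1$, and let $U\in\ZZ[j_0,\dots,j_{\ell-1}]$ have degree at most $D$. Then
\[
U\equiv Q^{-1}\sigma^{-2\ell k}\sum_{r<\ell'}A_r(j)\,j_1^r\pmod{\ell^{k-1}\cO[[q]]}
\]
for some polynomials $A_r$ of degree at most $D+\ell+2\ell^2k$.
\end{lem}

\begin{proof}
Let $c,c'$ run over the $\ell'$ nonzero squares modulo $\ell$, and let $U^{(c)}$ be the image of $U$ under $j_b\mapsto j_{cb}$. Define $\phi_r$ by the polynomial identity
\[
\sum_cU^{(c)}\prod_{c'\neq c}(Z-j_{c'})=\sum_{r<\ell'}\phi_rZ^r .
\]
Taking $Z=j_1$ gives $QU=\sum\phi_rj_1^r$, where $Q=\prod_{c\neq1}(j_1-j_c)$. Each factor of $Q$ is $\varpi q^{-1}$ times a unit of $\cO[[q]]$. Hence $Q^{-1}j_1^r\in\ell^{-1}\cO[[q]]$ for $r<\ell'$, and it is enough to approximate each $\phi=\phi_r$ modulo $\ell^k\cO[[q]]$. By \eqref{diamond}, $\phi$ is a regular function on $Y_0(\ell^2)$. It has a pole of order at most $D+\ell$ at $\infty$. It is integral over $\ZZ[j]$, because the $j_b$ are.

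Let $\beta_1,\beta_2,\dots\in\cO$ be unramified lifts of the supersingular $j$-invariants in characteristic $\ell$, and put $\sigma=\prod(j-\beta_i)$. Then $\deg\sigma\leq\ell$. On the region
\[
\Omega=\{j\in\CC_\ell:\ |j-\beta_i|\geq|\ell|^{1/(2\ell)}\text{ for all }i\}
\]
the Hasse invariant has valuation at most $1/(2\ell)$. Wherever this valuation is less than $1/(\ell+1)$, the canonical subgroup of order $\ell^2$ defines a rigid analytic section of $Y_0(\ell^2)\to Y(1)$, which equips the Tate curve with its subgroup $\mu_{\ell^2}$ (\cite[Ch.~3]{Ka}, \cite[\S3]{Bu}). So $\phi$ becomes an analytic function of $j\in\Omega$, and substituting $j=j(q)$ recovers its $q$-expansion. By integrality, $|\phi|\leq1$ on the part of $\Omega$ where $|j|\leq1$. The Mittag-Leffler decomposition, whose pieces have norm at most that of the function \cite[\S2.2]{FP}, reads
\[
\phi=A(j)+\sum_i\sum_{t\geq1}\frac{c_{i,t}}{(j-\beta_i)^t},\qquad \deg A\leq D+\ell,\quad|c_{i,t}|\leq|\ell|^{t/(2\ell)} .
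\]
Since $(j-\beta_i)^{-1}\in q\cO[[q]]$, the terms with $t>2\ell k$ lie in $\ell^k\cO[[q]]$. The remaining terms add up to $\sigma^{-2\ell k}$ times a polynomial of the required degree.
\end{proof}

\begin{prop}\label{height}
Let $d\geq\ell^8+\ell^2\nu$ be an integer, and put $Y=4\Lambda Rd$. If $a_0,\dots,a_Y$ are algebraic, then
\[
\hgt(a_0:\dots:a_Y)\geq\Big(\frac{R}{36n}-C_1\Big)d\log\ell .
\]
\end{prop}

\begin{proof}
Put $s=\Lambda R$ and $M=sd$. Note that $n\leq\Lambda\leq s\leq\ell^5$, that $\Lambda s\leq d$, and that $|h|\leq d$ by Lemma \ref{dim}.

\medskip
\emph{The determinant.} The monomials $u$ in the $j_b$ of degree less than $\Lambda$ span $L$ over $\CC(j)$. So $W$ has a $\CC(j)$-basis consisting of $s$ products $u\cdot(\nabla^if)_b$ with $i<n$. Multiplying these by $j^a$, $0\leq a<d$, gives $M$ functions
\begin{equation}\label{rows}
\Phi=j^au\cdot(\nabla^if)_b\in q^{h-2d}\CC[[q]],
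\end{equation}
linearly independent over $\CC$. By \eqref{growth} they have growth $d+\ell^2(\Lambda+\nu+n)\leq2d$. By Lemma \ref{zero}, a nonzero linear combination of them has order at most $2sd+s^2\leq h-2d+Y$.

Form the matrix with one row for each $\Phi$, listing the coefficients of $1,q,\dots,q^Y$ in
\[
\Psi=(\Delta/q)^d\,q^{2d-h}\,\Phi .
\]
We have just seen that it has rank $M$. Fix a nonzero $M\times M$ minor $\delta$. The entries are linear forms in $a_0,\dots,a_Y$ with coefficients in $N^{-n}\ZZ[\zeta]$, so $\delta$ lies in the number field $K=\QQ(\zeta,a_0,\dots,a_Y)$. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value on $\QQ$, and put $\|a\|_v=\max_{m\leq Y}|a_m|_v$. At every finite place,
\begin{equation}\label{finite}
|\delta|_v^{1/M}\leq|N|_v^{-n}\|a\|_v .
\end{equation}

\medskip
\emph{Infinite places.} Embed $K$ in $\CC$ by $v$, and replace $f$ by $q^h\sum_{m\leq Y}a_mq^m$. This does not change the matrix. In the strip $1/(2s)\leq\im\tau\leq3/(2s)$ the truncated $f$ is bounded by $e^{O(d)}\|a\|_v$, while $j$ and $E_4E_6/\Delta$ are bounded by $e^{O(s)}$. Apply Cauchy's estimate $i$ times, on discs of radius $1/(2ns)$. On the line $\im\tau=1/s$ we obtain
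\[
|u\cdot(\nabla^if)_b|\leq e^{O(\Lambda s+ns+d)}\|a\|_v=e^{O(d)}\|a\|_v .
\]
On this line we also have $|\Delta^dj^a|=|E_4^{3a}\Delta^{d-a}|\leq s^{O(d)}$, $|q^{d-h}|\leq1$ and $|q|^{-Y}=e^{8\pi d}$. So every entry is at most $\ell^{O(d)}\|a\|_v$. As $M\leq d^2$, it follows that
\begin{equation}\label{infinite}
|\delta|_v^{1/M}\leq\ell^{O(d)}\|a\|_v .
\end{equation}

\medskip
\emph{Places above $\ell$.} Put $k=\lfloor Rd/(18n)\rfloor$. We claim that for $v\mid\ell$,
\begin{equation}\label{elladic}
|\delta|_v^{1/M}\leq\ell^{-(k-1)/2}\|a\|_v .
\end{equation}
Choose the isomorphism $\CC\cong\CC_\ell$ so that it induces $v$ on $K$, and scale $f$ so that $\|a\|_v=1$. For $\alpha\in h+\ZZ$ set
\[
\cI(\alpha)=q^\alpha\big(\cO[[q]]+q^{Y+1}\CC[[q]]\big).
\]
These $\cO[[q]]$-modules are stable under $\theta$ and decrease with $\alpha$. We have $\nabla^if\in\cI(h-i)$, and each $\Phi$ lies in $\cI(h-2d)$.

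For $x\in\ZZ_{(\ell)}$ the binomial coefficients $\binom xt$ are $\ell$-integral, so $j^x=q^{-x}(qj)^x$ lies in $q^{-x}(1+q\cO[[q]])$. Since $j_b/j\in1+\varpi\cO[[q]]$, there is a $\varpi$-adically convergent expansion
\[
(j^x)_b=j^x\sum_{t\geq0}\binom xt\Big(\frac{j_b}{j}-1\Big)^t=\sum_{t\geq0}(j_b-j)^t\,\frac{\partial^tj^x}{t!},
\]
whose $t$-th term is divisible by $\varpi^t$. Any $g\in\cI(\alpha)$ can be written as $\sum_{m\geq0}c_mj^{-\alpha-m}$ with $c_m\in\cO$ for $m\leq Y$. Therefore $\partial^tg/t!\in\cI(\alpha+t)$, and
\[
g_b\equiv\sum_{t<\ell k}(j_b-j)^t\,\frac{\partial^tg}{t!}\pmod{\ell^k\cI(\alpha)} .
\]

Insert this in \eqref{rows} with $g=\nabla^if$, and apply Lemma \ref{over} to each $j^au(j_b-j)^t$. This gives $\Phi\equiv\Phi^*$ modulo $\ell^{k-1}\cI(h-2d)$, where
\[
\Phi^*=Q^{-1}\sigma^{-2\ell k}\sum_{r<\ell'}j_1^r\sum_{t<\ell k}A_{r,t}(j)\,\frac{\partial^t\nabla^if}{t!},\qquad
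\deg A_{r,t}\leq d+\Lambda+t+\ell+2\ell^2k .
\]
By \eqref{higher}, the inner sum multiplied by $(j(j-1728))^{\ell k}$ is an element of $\cM$ of growth
\[
d+\Lambda+\ell+\nu+n+2\ell^2k+2\ell k\leq 2d+3\ell^2k .
\]
By Lemma \ref{dim}, all the $\Phi^*$ lie in a single $\CC$-space of dimension at most
\[
\frac\ell2\cdot n(3d+3\ell^2k)\leq\frac{3n\ell d}{2}+\frac{\ell^3Rd}{12}\leq\frac{\ell^3Rd}{6}\leq\frac M2 .
\]
Multiplication by $(\Delta/q)^d$ preserves $\cI(h-2d)$. So our matrix has entries in $\cO$ and is congruent modulo $\ell^{k-1}$ to a matrix of rank at most $M/2$. Expanding $\delta$ multilinearly in the rows proves \eqref{elladic}.

\medskip
Combining \eqref{finite}, \eqref{infinite} and \eqref{elladic} in the product formula for $\delta$, we get
\[
0\leq\hgt(a_0:\dots:a_Y)+n\log N+O(d\log\ell)-\tfrac12(k-1)\log\ell .
\]
Since $n\log N\leq d$, the Proposition follows.
\end{proof}

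\section{Representations of the modular group}\label{S3}

Proposition \ref{height} is useful when $R$ is a large multiple of $n$. We now show that this is so unless $f$ has congruence type, and then prove the theorems. We keep the notation of Section \ref{S2}, and we need the following known facts.
\begin{enumerate}
\item[(F1)] A complex linear algebraic group has a finite subgroup meeting every connected component \cite[5.11]{BS}.
\item[(F2)] If $\ell>2m+1$, a finite subgroup of $\GL_m(\CC)$ has a normal abelian Sylow $\ell$-subgroup \cite{FT}.
\item[(F3)] Let $\Gamma^*=\omega^{-1}\Gamma\omega$, where $\omega=\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$. Then $\SL_2(\ZZ[1/\ell])$ is the amalgam of $\Gamma$ and $\Gamma^*$ over their intersection $\Gamma_0(\ell)$ (Ihara; see \cite[II.1.4]{Se2}).
\item[(F4)] A finite-dimensional complex representation of $\SL_2(\ZZ[1/\ell])$ agrees with an algebraic representation of $\SL_2(\CC)$ on a subgroup of finite index, and every subgroup of finite index is a congruence subgroup \cite{Se1}.
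\item[(F5)] The Schur multiplier of $\SL_2(\ZZ/m)$ has order at most $2$ \cite{Be}.
\end{enumerate}

\begin{lem}\label{dense}
If $\ell>2m+1$, then the images of $\Gamma$ and $\Gamma(\ell^2)$ under any representation $\Gamma\to\GL_m(\CC)$ have the same Zariski closure.
\end{lem}

\begin{proof}
The quotient $E$ of the first closure by the second is a quotient of $\SL_2(\ZZ/\ell^2)$, so it is generated by elements of $\ell$-power order. By (F1) it is also a quotient of a finite subgroup of $\GL_m(\CC)$. By (F2), $E$ is then an abelian $\ell$-group. But the abelianization of $\Gamma$ has order $12$, so $E$ is trivial.
\end{proof}

\begin{lem}\label{central}
If $12\mid m$, then $[\Gamma,\Gamma(m)]$ contains $\Gamma(2m)$.
\end{lem}

\begin{proof}
The groups $\Gamma$ and $\SL_2(\ZZ/m)$ have the same abelianization. By (F5) and the five-term homology sequence, $[\Gamma,\Gamma(m)]$ has index at most $2$ in $\Gamma(m)$. The map
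\[
1+m\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto a+b+c\bmod2
\]
is a nontrivial character of $\Gamma(m)/\Gamma(2m)$, invariant under conjugation by $S$ and $T$. So $[\Gamma,\Gamma(m)]$ is its kernel.
\end{proof}

\begin{prop}\label{rank}
If $\ell>2(R^2+n^2)+1$, then the conclusions of Theorem \ref{thm1} hold.
\end{prop}

\begin{proof}
We may assume that the components of $F$ are a basis of $V$. This preserves the diagonalizability of $\rho(T)$. Let $A$ be the linear span of $\rho(\Gamma)$. Since $\Gamma(\ell^2)\subseteq\Gamma'$, Lemma \ref{dense} shows that $A=\CC[\Gamma']/I$, where $I$ is the annihilator of $V$. In particular $V$ is spanned by the $f\circ\gamma$ with $\gamma\in\Gamma'$.

\medskip
We first extend the conjugation action of $\Gamma$ on $A$ to $\SL_2(\ZZ[1/\ell])$. The group $\Gamma'=\omega^{-1}(\pm\Gamma(\ell))\omega$ is normal in $\Gamma^*$. For $\xi\in\Gamma^*$, the space $V\circ\xi$ is therefore a $\Gamma'$-module, with annihilator $\xi^{-1}I\xi$. It depends only on the coset $\Gamma_0(\ell)\xi$. There are $\ell+1$ cosets, and $\ell$ of them are represented by the translations by $b/\ell$. The corresponding modules are generated by the $f_b$.

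Let $\mathbf w$ be a column vector whose entries are an $L$-basis of $W$. It satisfies a first order linear system of rank $R$ over $L$, as does $\mathbf w\circ\gamma$ for every $\gamma\in\Gamma'$. So $\mathbf w$ generates a $\Gamma'$-module of dimension at most $R$. Each $f_b$ is an $L$-linear combination of the entries of $\mathbf w$, and hence generates a quotient of this module. The module belonging to the remaining coset has dimension at most $n$. Thus
\[
J=\bigcap_{\xi\in\Gamma^*}\xi^{-1}I\xi
\]
has codimension at most $R^2+n^2$ in $\CC[\Gamma']$.

Now $\Gamma^*\cong\SL_2(\ZZ)$ acts on $\CC[\Gamma']/J$ by conjugation, and the two-sided ideal $I/J$ is stable under $\Gamma'$. By Lemma \ref{dense} it is stable under $\Gamma^*$, so $\Gamma^*$ acts on $A$. On $\Gamma_0(\ell)$ this action is conjugation through $\rho$, as one sees on the spanning set $\rho(\Gamma')$. By (F3) we obtain the desired action of $\SL_2(\ZZ[1/\ell])$.

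\medskip
Let $\mathcal G$ be the Zariski closure of $\rho(\Gamma)$, and let $\Ad:\mathcal G\to\GL(A)$ be conjugation. Its kernel is the center of $\mathcal G$. By (F4) there are an algebraic homomorphism $\psi:\SL_2(\CC)\to\GL(A)$ and a multiple $m$ of $12$ such that $\Ad\rho=\psi$ on $\Gamma(m)$. As $\Gamma(m)$ is Zariski dense in $\SL_2(\CC)$, the image of $\psi$ lies in $\Ad\mathcal G$. Since $\SL_2(\CC)$ is semisimple and simply connected, $\psi$ has a unique algebraic lift $\varphi:\SL_2(\CC)\to\mathcal G$. For $\gamma\in\Gamma$, the map $g\mapsto\rho(\gamma)\varphi(\gamma^{-1}g\gamma)\rho(\gamma)^{-1}$ also lifts $\psi$, as one checks on $\Gamma(m)$, so it equals $\varphi$.

It follows that $g\mapsto\rho(g)\varphi(g)^{-1}$ is a homomorphism from $\Gamma(m)$ to the center of $\mathcal G$, invariant under conjugation by $\Gamma$. By Lemma \ref{central},
\[
\rho=\varphi\quad\text{on }\Gamma(2m).
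\]
If $\rho(T)$ is diagonalizable, then the unipotent matrix $\varphi(T^{2m})$ is the identity. In that case $\varphi$ is trivial and $f$ is a modular function on $\Gamma(2m)$.

\medskip
In general, put
\[
P(\tau)=\begin{pmatrix}1+\frac{\pi i}{6}\tau E_2&\tau\\[2pt] \frac{\pi i}{6}E_2&1\end{pmatrix}\in\SL_2(\CC).
\]
The transformation law of $E_2$ gives $P(\gamma\tau)=\gamma P(\tau)\operatorname{diag}(c\tau+d,(c\tau+d)^{-1})$ for $\gamma\in\Gamma$ with bottom row $(c,d)$. Hence the coordinates of $\varphi(P)^{-1}F$, in a basis of weight vectors for $\varphi$, are weakly holomorphic modular forms of integral weights on $\Gamma(2m)$. Multiplying back by $\varphi(P)$ expresses $f$ as a polynomial in $\tau$ whose coefficients have congruence type. Both $f$ and these coefficients have period $2mN$, so the polynomial reduces to its constant term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
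Suppose that the conclusions of Theorem \ref{thm1} fail. By Proposition \ref{rank}, $2(R^2+n^2)+1\geq\ell\geq C_0n^2$. We fix $C_0\geq300$ large enough that this forces $R\geq72C_1n$. Put $d=\lfloor X/(4\Lambda R)\rfloor$. Since $8\Lambda R\leq4n\ell^4\leq\ell^5$, we have
\[
d\geq\frac{X}{8\Lambda R}\geq\ell^8+\ell^2\nu .
\]
Adding coordinates does not lower the height, so Proposition \ref{height} gives
\[
\hgt(a_0:\dots:a_X)\geq\frac{Rd}{72n}\geq\frac{X}{576n\Lambda}\geq\frac{X}{288n\ell^3}>\frac{X}{\ell^4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In case (a) the height is at most $\log H\leq X/\ell^4$, and Theorem \ref{thm3} applies.

For (b), let $|\re\tau|\leq1$ and $\im\tau=y\leq1$. A matrix $\gamma$ carrying $\tau$ into the fundamental domain has entries $O(1/y)$, and $\im\gamma\tau\leq1/y$. By the Euclidean algorithm, $\gamma^{-1}$ is a word of length $O(1/y)$ in $S$ and $T^{\pm1}$. So $\log|f(\tau)|\leq O((\nu+\log B)/y)$. Take $y=1/(20\ell^4)$, and note that $h\leq X$ by Lemma \ref{dim}. For $m\leq X$ and $C$ large enough, Cauchy's estimate gives
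\[
\log|a_m|\leq\frac{4\pi X}{20\ell^4}+O\big(\ell^4(\nu+\log B)\big)\leq\frac{X}{\ell^4}.
\]
Theorem \ref{thm3} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $y\leq1$. As a function of $z=q^{-1/w}$, the Hauptmodul $t=z+O(1/z)$ is univalent on $|z|>e^{2\pi/(wy)}$, that is, on $\im\tau>1/y$. By the Koebe--Bieberbach bound, the values that it omits there have absolute value at most $2e^{2\pi/(wy)}$. No point with $\im\tau=y$ is $\Gamma$-equivalent to a point of this region, so the same bound holds for $t$ on the line $\im\tau=y$. Taking $y=m^{-1/2}$ gives
\[
|b_m|\leq2e^{4\pi\sqrt m/w}.
\]
Now $j$ is a rational function of $t$. Applying an automorphism of $\CC$ to this rational function preserves its degree and ramification. So every conjugate of the series $t$ is again a normalized Hauptmodul with the same $n$ and $w$, and the bound holds for all conjugates of $b_m$.

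Write $t$ as a sum of series $f$ according to the class of the exponent modulo $\ZZ$. Each nonzero $f$ is a linear combination of the $t(\tau+i)$. It is therefore a component of a vector-valued modular function of dimension at most $n$, with $\nu=1$, $N=w\leq n$ and $\rho$ of finite image. Choose an admissible $\ell=O(n^2)$ and put $X=2\ell^{13}$. By Lemma \ref{dim}, the coefficients $a_0,\dots,a_X$ of $f$ are coefficients of $q^{m/w}$ in $t$ with $m\leq2wX=O(n^{27})$. They are algebraic integers by hypothesis, so
\[
\hgt(a_0:\dots:a_X)\leq\log2+4\pi\sqrt{2X}\leq X/\ell^4 .
\]
By Theorem \ref{thm3} each $f$, and hence $t$, is invariant under a congruence subgroup. Since $G$ is the stabilizer of $t$, it is a congruence subgroup.
\end{proof}

\section{Final remarks}

Neither $\nu$ nor $\log H$ can be replaced by a quantity of smaller order in Theorem \ref{thm1}(a). Consider
\[
g=(1-\lambda(2\tau))^{1/3}=\prod_{m\geq1}\Big(\frac{1-q^{2m-1}}{1+q^{2m-1}}\Big)^{8/3}=1-\tfrac{16}{3}q+\cdots,
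\]
a modular function on a subgroup of index $3$ in $\Gamma_0(4)$. Its cube is not a cube modulo $3$, so by Gauss's lemma $g$ has unbounded denominators, and it does not have congruence type. Yet the coefficients of $9^Xg$ up to $q^X$ are integers of size $e^{O(X)}$. Similarly, let $J_\nu=q^{-\nu}+O(q)$ be the Faber polynomial in $j$. The first $\nu$ coefficients of $J_\nu+g$ are $1,0,\dots,0$. In both families $N=1$ and the dimension is bounded.

\medskip
If the $a_m$ are rational and $f$ does not have congruence type, we may let $X\to\infty$ in Theorem \ref{thm3}. The common denominator of $a_0,\dots,a_X$ is then at least $\exp((\ell^{-4}-o(1))X)$. This limiting case recovers the theorem of \cite{CDT} and covers the logarithmic forms in Question 7.4.3 of that paper. It does not give the rate $\gg1/N$, in terms of the Wohlfahrt level alone, that is conjectured in \cite{Gu}.

\medskip
We have made no attempt to lower the powers of $\ell$, and our bounds are far beyond the orders used in computations such as \cite{GS}. The true dependence on the dimension remains open.

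\end{document}
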